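\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\theoremstyle{definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\f}{\mathsf{f}}
\newcommand{\p}{\mathsf{p}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gr}{\mathrm{Gr}}

\title{Finiteness of Landau--Ginzburg models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Smooth Fano varieties of a given dimension form finitely many families. We prove a mirror counterpart of this theorem, without assuming that a mirror Fano variety exists. In every dimension there are finitely many maximally degenerate Landau--Ginzburg models of bounded level that are Hodge--Tate or tempered. Moreover, up to birational changes of variables and affine changes of values, only finitely many tempered Laurent polynomials in $n$ variables with rational coefficients admit a log Calabi--Yau compactification.
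\end{abstract}

\maketitle

\section{Introduction}

Mirror Symmetry attaches to a smooth Fano $n$-fold $X$ a pencil of Calabi--Yau varieties. In the basic examples this pencil compactifies to a morphism $\f\colon Z\to\PP^1$ whose fiber over infinity is a reduced anticanonical divisor. Cheltsov and Przyjalkowski conjectured in \cite{CP} that this fiber has $h^0(-K_X)-1$ components. They proved it for the standard mirrors of threefolds, of complete intersections, and of certain toric varieties. An earlier conjecture expresses $h^{1,n-1}(X)$ through the components of the other fibers, see \cite{PS}.

By \cite{KMM}, smooth Fano $n$-folds form finitely many families. If they are to be classified through their mirrors, as proposed in \cite{CCGGK}, then the list of candidate mirrors should be finite too. This cannot be deduced from \cite{KMM}, because a given pencil is not known to come from a smooth Fano variety. We prove such a finiteness theorem in all dimensions.

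\begin{definition}
\label{definition:LG}
A \emph{Landau--Ginzburg model} of dimension $n\geqslant 2$ consists of a proper rationally connected complex $n$-fold $Z$ with terminal singularities and a surjective morphism $\f\colon Z\to\PP^1$ with connected fibers, such that
$$
D=\f^*(\infty)\sim -K_Z
$$
and $(Z,D)$ is log canonical. Two models are \emph{equivalent} if $\f'\circ\varphi=a\f+b$ for a birational map $\varphi\colon Z\dashrightarrow Z'$ and some $a\in\CC^*$, $b\in\CC$. A model is \emph{defined over} $k\subset\CC$ if it is birational over $\PP^1$ to the complexification of a smooth projective $k$-variety with a morphism to $\PP^1_k$.
\end{definition}

The map $\varphi$ is automatically an isomorphism in codimension one (Lemma~\ref{lemma:divisors}). Let $\Omega$ be a rational $n$-form on $Z$ with divisor $-D$. We call the model \emph{maximal} if some smooth variety birational to $Z$ has a point with local coordinates $z_i$ in which
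\begin{equation}
\label{equation:corner}
\Omega=u\,\frac{dz_1}{z_1}\wedge\ldots\wedge\frac{dz_n}{z_n},\qquad u(0)\ne 0,
\end{equation}
with $u$ regular. This means that the fiber over infinity is maximally degenerate. We fix such a point and scale $\Omega$ so that $u(0)=(2\pi i)^{-n}$. Every log Calabi--Yau compactification of a Laurent polynomial in the sense of \cite{CP} is a maximal model (Lemma~\ref{lemma:Laurent}).

Landau--Ginzburg models have moduli, which are mirror to the choice of a complexified K\"ahler class on $X$, see \cite{KKP,DHKOP}. So a finiteness theorem must single out the members that correspond to the anticanonical class. One does this with periods. A \emph{smooth model} of $(Z,\f)$ is a smooth variety $Y$ birational to $Z$ on which $\f$ is a proper morphism to $\A^1$. If $Z$ is smooth, one can take $Y=Z\setminus D$. The form $\Omega$ is regular on $Y$. Let $W_\bullet$ be the weight filtration, and put
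$$
\Pi(Y)=\Big\{\int_\gamma\Omega\ \Big|\ \gamma\in W_{2-2n}H_n(Y,\ZZ)\Big\}\subset\CC.
$$
This group contains $\ZZ$ and does not depend on $Y$ (Section~\ref{section:Hodge}).

\begin{definition}
The \emph{level} of a maximal model is the index $[\Pi(Y):\ZZ]$, possibly infinite. The model is \emph{tempered} if all periods of $\Omega$ on $Y$ are rational. It is \emph{Hodge--Tate} if $H^n(Y,\QQ)$ is of Hodge--Tate type for some smooth model $Y$.
\end{definition}

The numbers $\exp(2\pi i\int_\gamma\Omega)$, for $\gamma$ as above, are the canonical coordinates of the model. They are expected to be trivial for the anticanonical class, and the level is the order of the group they generate. Hodge--Tate conditions are expected of mirrors of smooth Fano varieties, see \cite{KKP,Sh,Ha}. Temperedness comes from \cite{RV,DK}, and it appears in Mirror Symmetry in \cite{GKS,Ov}. We use its cohomological version. Note that a tempered model has finite level.

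\begin{example}
Givental's models of smooth toric Fano varieties and of Fano complete intersections in projective spaces are Hodge--Tate of finite level (Proposition~\ref{proposition:Givental}). They are defined over $\QQ$.
\end{example}

Here is our main result.

\begin{theorem}
\label{theorem:main}
Fix positive integers $n\geqslant 2$, $N$, and $d$. Consider maximal Landau--Ginzburg models of dimension $n$ that are Hodge--Tate or tempered. Up to equivalence,
\begin{enumerate}
\item only finitely many of them have level at most $N$;
\item only finitely many of them have finite level and are defined over a number field of degree at most $d$.
\end{enumerate}
\end{theorem}

Nothing is assumed here about the topology of the fibers. Likewise, the next statement assumes nothing about Newton polytopes or the size of coefficients.

\begin{corollary}
\label{corollary:Laurent}
Fix $n\geqslant 2$ and $d$. There are Laurent polynomials $\p_1,\ldots,\p_m$ in $n$ variables with the following property. Let $\p$ be a Laurent polynomial in $n$ variables over a number field of degree at most $d$. Suppose that $\p$ has a log Calabi--Yau compactification that is tempered, or is Hodge--Tate of finite level. Then
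$$
\p=a\,(\p_i\circ\varphi)+b
$$
for some $i$, some $a\in\CC^*$ and $b\in\CC$, and some birational transformation $\varphi$ of $(\CC^*)^n$ that preserves the invariant volume form up to sign. For every $j\geqslant 0$, the constant terms of $\p^j$ and $(a\p_i+b)^j$ coincide.
\end{corollary}

Neither the bound on $N$ nor the bound on $d$ can be dropped, see Example~\ref{example:sharp}. The conjectures mentioned above, together with \cite{KMM}, also predict that numbers of components of fibers are bounded in each dimension. This holds for all models.

\begin{proposition}
\label{proposition:components}
There is a constant $c(n)$ such that every Landau--Ginzburg model of dimension $n$ satisfies $\sum_{P\in\PP^1}(\rho_P-1)\leqslant c(n)$, where $\rho_P$ is the number of components of $\f^{-1}(P)$. In particular, the fiber over infinity has at most $c(n)+1$ components.
\end{proposition}

For $n=2$, Theorem~\ref{theorem:main} can be read off from the Torelli theorem for anticanonical pairs \cite{GHK}. A related result is the finiteness of exact polynomials of genus at most one with a fixed Newton polygon \cite{GM}. In higher dimensions we start from the boundedness theorem of Han and Jiang \cite{HJ}, see also \cite{Bi}. Proposition~\ref{proposition:components} is a short consequence of it. Our contribution is the passage from a bounded family to a finite set.

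This passage rests on two facts. First, a Hodge--Tate model, or a model whose volume form stays real, cannot move while its canonical coordinates are fixed. Second, in finite level, the canonical coordinates of a suitable birational model lie in an extension of bounded degree of the field of definition. The infinitesimal Torelli argument below follows Kawamata and Ambro, see \cite{Am}. The use of o-minimality to control a real-analytic locus of periods is in the spirit of \cite{BGST}.

\begin{remark}
Our bounds are not effective. We do not construct Fano varieties from the models on the finite list. Nor do we settle the inequality $h^0(-K_X)\geqslant 2$ for all smooth Fano varieties, which is raised in \cite{CP}.
\end{remark}

The paper is organized as follows. Section~\ref{section:bounded} treats boundedness, and Section~\ref{section:Hodge} collects the Hodge theory we need. The two parts of Theorem~\ref{theorem:main} are proved in Sections~\ref{section:rigidity} and~\ref{section:roots}. Section~\ref{section:Laurent} deals with Laurent polynomials.

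\section{Bounded models}
\label{section:bounded}

Let $(Z,\f)$ be a Landau--Ginzburg model of dimension $n$. We identify prime divisors on varieties birational to $Z$ with valuations of $\CC(Z)$.

\begin{lemma}
\label{lemma:divisors}
Let $B$ be $\PP^1$ or $\A^1$. Let $T$ be a smooth variety birational to $Z$ on which $\f$ is a proper morphism to $B$. Then $E=\mathrm{div}_T(\Omega)+\f^*(\infty)$ is effective, and $T\setminus E$ has the same prime divisors as the preimage of $B$ in $Z$. If $B=\PP^1$, then $E$ is the only member of $|K_T+\f^*(\infty)|$.
\end{lemma}

\begin{proof}
The discrepancy over $Z$ of a divisorial valuation $G$ is
$$
a(G)=\mathrm{ord}_G(\Omega)+\max\big(0,-\mathrm{ord}_G(\f)\big).
$$
Since $Z$ is terminal, $a(G)\geqslant 0$, with equality exactly for divisors on $Z$. Hence $E\geqslant 0$. If $G$ is exceptional over the smooth variety $T$, then $a(G)\geqslant 1+\mathrm{ord}_G(E)>0$. A divisor on the preimage of $B$ in $Z$ has a center on $T$ by properness, so it is a divisor on $T$. This proves the first claim. If $B=\PP^1$, it follows that a function with poles only along $E$ is regular on $Z$, hence constant.
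\end{proof}

Thus both the line $\CC\Omega$ and the set of prime divisors of $Z$ are determined by the function $\f\in\CC(Z)$.

\begin{theorem}[{\cite{HJ}}]
\label{theorem:HJ}
Fix $n$ and $l$. There is a number $v$ with the following property. Let $(Z',B')$ be a projective Kawamata log terminal pair of dimension $n$, with $Z'$ rationally connected and $l(K_{Z'}+B')\sim 0$. Then $Z'$ is isomorphic in codimension one to a normal projective variety that has a very ample divisor of degree at most $v$.
\end{theorem}

We apply this with $l=2$. Take a resolution $\mu\colon T\to Z$ with $T$ projective. Let $F_1$ and $F_2$ be general fibers of $T\to\PP^1$, and put $B_T=\frac12(F_1+F_2)$. The pair $(T,B_T)$ is Kawamata log terminal, and $2(K_T+B_T)\sim 2E$. The components of $E$ are exactly the $\mu$-exceptional divisors. For an ample divisor $H$ and any $m$ we have $h^0(T,mE+H)\leqslant h^0(Z,\mu_*H)$. So $E$ has numerical dimension zero.

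By \cite{Dr,Go}, the pair $(T,B_T)$ has a minimal model $(Z',B')$. Only components of $E$ are contracted on the way. The image of $E$ is nef of numerical dimension zero, so it is zero. Hence $Z'$ is isomorphic to $Z$ in codimension one, and $2(K_{Z'}+B')\sim 0$.

Theorem~\ref{theorem:HJ} now gives a normal projective variety $V$, isomorphic to $Z$ in codimension one, with a very ample divisor $A$ such that $A^n\leqslant v$. We choose one such $V$ for every $(Z,\f)$ and call it the \emph{bounded model}. Let $\Delta\subset V$ be the transform of $D$, and put
$$
U=V\setminus\big(\Delta\cup\mathrm{Sing}(V)\big).
$$
The function $\f$ is regular on $U$, though it need not define a morphism $V\to\PP^1$. Since the fibers of $\f$ are connected,
\begin{equation}
\label{equation:pencil}
H^0\big(V,\mathcal{O}_V(\Delta)\big)=H^0\big(Z,\mathcal{O}_Z(D)\big)=\CC\oplus\CC\f.
\end{equation}
So models with isomorphic pairs $(V,\Delta)$ are equivalent.

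Let $\Gamma\subset V\times\PP^1$ be the closure of the graph of $\f$. Adjunction on a general curve section of $V$ gives $\Delta\cdot A^{n-1}\leqslant (n-1)v+2$. The degree of $\Gamma$ in the Segre embedding is $A^n+n\Delta\cdot A^{n-1}$. Thus $V$, $\Delta$, and $\Gamma$ are reduced and equidimensional of bounded degree. It follows that all triples $(V,\Delta,\Gamma)$ occur as fibers of one projective family
\begin{equation}
\label{equation:family}
(\mathcal{V},\mathcal{D},\mathcal{G})\longrightarrow S
\end{equation}
with $S$ of finite type. By generic resolution and Noetherian induction, there is a constant $c(n)$ such that $b_n(U)\leqslant c(n)$ and each $V$ has a resolution with $b_2\leqslant c(n)$. That resolution is rationally connected. So $\mathrm{Cl}(Z)=\mathrm{Cl}(V)$ is finitely generated of rank at most $c(n)$.

\begin{proof}[Proof of Proposition~\ref{proposition:components}]
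A rational function on $Z$ whose divisor lies in fibers of $\f$ belongs to $\CC(\f)$. Hence the components of fibers generate a subgroup of $\mathrm{Cl}(Z)$ of rank $1+\sum(\rho_P-1)$.
\end{proof}

\begin{lemma}
\label{lemma:descent}
Suppose that $(Z,\f)$ is defined over a number field $k$. Then $V$ and $\Delta$ descend to an extension of $k$ whose degree is bounded in terms of $n$.
\end{lemma}

\begin{proof}
Let $T\to\PP^1_k$ be as in Definition~\ref{definition:LG}. By the uniqueness in Lemma~\ref{lemma:divisors}, the divisor $E$ is defined over $k$. Put $T^\circ=T\setminus E$. Since $H^1(T,\mathcal{O}_T)=0$, we have
$$
\mathrm{Pic}\big(T^\circ_{\bar k}\big)=\mathrm{Pic}\big(T^\circ_\CC\big)=\mathrm{Cl}(V).
$$
Modulo torsion, the Galois group acts here through a finite subgroup of $\mathrm{GL}_r(\ZZ)$ with $r\leqslant c(n)$. By Minkowski's bound, this action becomes trivial over an extension $k'$ of bounded degree.

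Represent the class of $A$ by a divisor on $T^\circ_{\bar k}$. Add up its conjugates over $k'$, and multiply by the order of the torsion subgroup. We get a divisor $A'$ on $T^\circ_{k'}$ whose class is a positive multiple of $A$. Since $T^\circ_\CC$ and $V$ have the same prime divisors,
$$
\mathrm{Proj}\bigoplus_{j\geqslant 0}H^0\big(T^\circ_{k'},jA'\big)
$$
is a $k'$-form of $V$. The function $\f$ on it is defined over $k'$, and so is its polar divisor $\Delta$.
\end{proof}

\section{Hodge structures}
\label{section:Hodge}

From now on $(Z,\f)$ is maximal. Integral homology and cohomology are taken modulo torsion. The group $W_{-j}H_n$ is the annihilator of $W_{j-1}H^n$. Let $T$ be a smooth variety birational to $Z$ on which $\Omega$ is regular. We denote by $\Pi_0(T)\subset\Pi(T)$ the groups of periods of $\Omega$ over $W_{-2n}H_n(T,\ZZ)$ and $W_{2-2n}H_n(T,\ZZ)$, respectively.

\begin{lemma}
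\label{lemma:torus}
One has $1\in\Pi_0(T)$.
\end{lemma}

\begin{proof}
We may shrink $T$ and regard it as an open subset of the variety that carries the point \eqref{equation:corner}. Near this point, the complement of $T$ lies in the zero set of a nonzero regular function $h$. A suitable toric modification in the coordinates $z_i$ has a smooth chart at whose origin $h$ is a monomial times a unit. There $\Omega$ again has the form \eqref{equation:corner}, with the same $u(0)$ up to sign.

After shrinking $T$ once more, this origin is a zero-dimensional stratum of a normal crossing compactification of $T$. Integration over a small real $n$-torus around it is $(2\pi i)^n$ times the $n$-fold residue. So it kills $W_{2n-1}H^n(T)$ and takes $\Omega$ to $\pm 1$.
\end{proof}

\begin{lemma}
\label{lemma:types}
Suppose that every prime divisor of $Z\setminus D$ is a divisor on $T$. Then $F^nH^n(T)=\CC\Omega$. Moreover, $\Gr^W_{2n}H^n(T)$ has rank one, $\Gr^W_{2n-1}H^n(T)=0$, and $\Gr^W_{2n-2}H^n(T)$ has type $(n-1,n-1)$.
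\end{lemma}

\begin{proof}
By \cite{De}, the space $F^n$ consists of the regular $n$-forms on $T$ with at most simple poles along all divisorial valuations. It contains $\Omega$, because $(Z,D)$ is log canonical. If it contains $g\Omega$, then $g$ has no poles on $Z$, so $g$ is constant.

By Lemma~\ref{lemma:torus}, we have $\Omega\notin W_{2n-1}$. Thus $h^{n,n}=1$ and $h^{n,q}=h^{q,n}=0$ for $q<n$. The remaining claims follow, since all types $(p,q)$ in $H^n(T)$ satisfy $p,q\leqslant n$.
\end{proof}

This applies to smooth models by Lemma~\ref{lemma:divisors}. It also applies to $U$. We put
$$
\ell(U)=[\Pi(U):\Pi_0(U)].
$$
This index does not depend on the scaling of $\Omega$.

\begin{lemma}
\label{lemma:kernel}
Let $C\subset T$ be closed of codimension at least two. Then the kernel of $H^n(T)\to H^n(T\setminus C)$ has only types $(p,q)$ with $p,q\leqslant n-2$.
\end{lemma}

\begin{proof}
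Stratify $C$ by smooth varieties. A stratum $C'$ of codimension $c$ contributes $H^{n-2c}(C')(-c)$ to $H^n_C(T)$. The types of this group satisfy $p,q\leqslant n-c$.
\end{proof}

Let $Y$ and $Y'$ be two smooth models. Both are proper over $\A^1$, so there is a third one with proper birational morphisms $\alpha\colon Y''\to Y$ and $\beta\colon Y''\to Y'$. The map
\begin{equation}
\label{equation:correspondence}
\beta_*\alpha^*\colon H^n(Y,\ZZ)\longrightarrow H^n(Y',\ZZ)
\end{equation}
is a morphism of mixed Hodge structures that takes $[\Omega]$ to $[\Omega]$. Its transpose shows that $\Pi(Y')\subset\Pi(Y)$. By symmetry, neither $\Pi(Y)$ nor temperedness depends on $Y$.

\begin{lemma}
\label{lemma:transfer}
Let $Y'$ be a smooth model that contains $U$. Let $I$ be the image of $H^n(Y',\CC)$ in $H^n(U,\CC)$.
\begin{enumerate}
\item If the level is finite, then $\ell(U)$ divides it.
\item If the model is tempered, then $[\Omega]\in H^n(U,\QQ)$.
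\item If the model is Hodge--Tate, then $I\cap F^{n-1}\cap W_{2n-3}=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Such a $Y'$ exists: resolve the part of $\Gamma$ over $\A^1$. The first claim follows from $\ZZ\subset\Pi_0(U)\subset\Pi(U)\subset\Pi(Y')$. The second follows by restriction from $Y'$.

For the third, choose $Y$ with $H^n(Y)$ of Hodge--Tate type. By Lemma~\ref{lemma:divisors}, every prime divisor of $U$ is a divisor on $Y$. So there is an open set $U_0\subset U$, with complement of codimension at least two, that is also open in $Y$ and over which $\alpha$ and $\beta$ are isomorphisms. For $y\in H^n(Y')$ we have $y|_{U_0}=(\alpha_*\beta^*y)|_{U_0}$. Hence $I$ restricts into the image of $H^n(Y)$ in $H^n(U_0)$.

That image is of Hodge--Tate type, so it meets $F^{n-1}\cap W_{2n-3}$ trivially. Finally, restriction to $U_0$ is injective on $F^{n-1}H^n(U)$ by Lemma~\ref{lemma:kernel}.
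\end{proof}

\section{Rigidity}
\label{section:rigidity}

By Lemma~\ref{lemma:transfer}(1), the first part of Theorem~\ref{theorem:main} follows from the next statement. Its proof occupies this section.

\begin{proposition}
\label{proposition:rigidity}
Fix $n$ and $N$. The maximal models of dimension $n$ that are Hodge--Tate or tempered and satisfy $\ell(U)\leqslant N$ give finitely many pairs $(V,\Delta)$ up to isomorphism.
\end{proposition}

We treat the Hodge--Tate models and the tempered ones separately. In either case, let $\Sigma\subset S(\CC)$ be the set of points of the family \eqref{equation:family} that come from these models. By Noetherian induction, we may assume that $S$ is integral and $\Sigma$ is Zariski dense. We are also free to replace $S$ by a connected finite \'etale cover of a dense open subset.

A constructible condition that holds on $\Sigma$ holds on a dense open set. Resolving $\mathcal{G}$ and shrinking $S$, we can therefore arrange the following.
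\begin{itemize}
\item The base $S$ is smooth and quasi-projective. The morphism $\mathcal{V}\to S$ is flat with normal irreducible fibers, and the fibers of $\mathcal{D}$ are reduced divisors in them. We write $\mathcal{U}$ for the complement of $\mathcal{D}$ in the smooth locus of $\mathcal{V}\to S$.
\item There is a smooth projective family $\pi\colon\mathcal{T}\to S$ with a birational morphism $\mathcal{T}\to\mathcal{V}$ that is an isomorphism over $\mathcal{U}$. The complement $\mathcal{B}=\mathcal{T}\setminus\mathcal{U}$ is a relative simple normal crossing divisor.
\item The function $\f$ is regular on $\mathcal{U}$ and extends to a morphism $\mathcal{T}\to\PP^1$. So $\mathcal{Y}=\mathcal{T}\setminus\f^{-1}(\infty)$ is the complement of some components of $\mathcal{B}$.
\end{itemize}
The groups $H^n(U_s,\ZZ)$ form an admissible graded-polarizable variation of mixed Hodge structures $\mathbb{H}$ on $S$, see \cite{SZ}. The images $I_s$ of $H^n(Y_s)$ form a subvariation. Hodge numbers are constant, so Lemma~\ref{lemma:types} describes the top weights for all $s$. The pieces $\Gr^W_{2n}$ and $\Gr^W_{2n-2}$ are polarized of Tate type and therefore have finite monodromy. We make this monodromy trivial.

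Let $\tau$ be a flat generator of $W_{-2n}H_n(U_s,\ZZ)$. The line bundle
$$
F^n=\pi_*\Omega^n_{\mathcal{T}/S}(\log\mathcal{B})
$$
has a unique holomorphic section $\omega$ with $\int_\tau\omega=1$. For $s\in\Sigma$, the form $\omega_s$ is regular on $Y_s$ and has divisor $-\Delta_s$ on $V_s$. These are constructible conditions on the line $F^n_s$. So we may assume them for all $s$. In particular, $[\omega_s]\in I_s$.

\begin{lemma}
\label{lemma:Torelli}
Let $\mathbb{D}\to S$ be a holomorphic map from a disc along which $[\omega]$ is flat. Then the pairs $(V_t,\Delta_t)$, $t\in\mathbb{D}$, are all isomorphic.
\end{lemma}

\begin{proof}
Pull the families back to $\mathbb{D}$, keeping the notation. Consider the exact sequence
$$
0\to dt\wedge\Omega^{n-1}_{\mathcal{T}/\mathbb{D}}(\log\mathcal{B})\to\Omega^n_{\mathcal{T}}(\log\mathcal{B})\to\Omega^n_{\mathcal{T}/\mathbb{D}}(\log\mathcal{B})\to 0.
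$$
Its connecting map is the map $F^n\to\Gr_F^{n-1}$ induced by the Gauss--Manin connection \cite[\S 1.4]{Katz}. So it kills $\omega$. Since $\mathbb{D}$ is Stein, $\omega$ lifts to a section $\widehat\omega$ of $\Omega^n_{\mathcal{T}}(\log\mathcal{B})$.

Wherever $dt\wedge\widehat\omega$ generates $\Omega^{n+1}_{\mathcal{T}}(\log\mathcal{B})$, the equation
$$
\iota_\xi(dt\wedge\widehat\omega)=\widehat\omega
$$
defines a holomorphic vector field $\xi$ tangent to $\mathcal{B}$. Multiplying the equation by $dt$, we get $\xi(t)=1$. The field $\xi$ is defined on $\mathcal{U}$ and at general points of the transform of $\mathcal{D}$. Thus it is defined on the normal space $\mathcal{V}$ outside a subset of codimension two. It extends to a derivation of $\mathcal{O}_{\mathcal{V}}$ that preserves the ideal of the reduced divisor $\mathcal{D}$.

Such a derivation has local flows, and they preserve $\mathcal{D}$, see \cite{Kaup}. Since $\mathcal{V}\to\mathbb{D}$ is proper and $\xi(t)=1$, these flows identify nearby pairs $(V_t,\Delta_t)$. The identifications are algebraic, because the fibers are projective.
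\end{proof}

\begin{lemma}
\label{lemma:derivative}
For every $s\in S$ and every real tangent vector $w$ at $s$, one has
$$
\nabla_w[\omega]\in I_s\cap F^{n-1}\cap W_{2n-3}.
$$
\end{lemma}

\begin{proof}
The derivative lies in $I_s$, because $I$ is a local subsystem. It lies in $F^{n-1}$ by Griffiths transversality, because $\omega$ is holomorphic.

Let $\gamma$ be a multivalued flat section of $W_{2-2n}H_n(U_s,\ZZ)$. Monodromy changes it only by multiples of $\tau$. So
$$
q_\gamma=\exp\Big(2\pi i\int_\gamma\omega\Big)
$$
is a holomorphic function on $S$. If $\gamma\in\ZZ\tau$, it equals $1$. Otherwise $\tau$ and $\gamma$ span, up to a Tate twist, an admissible extension of $\ZZ(0)$ by $\ZZ(1)$ with extension class $q_\gamma$. Such extensions are classified by invertible regular functions. So the locus $q_\gamma^{N!}=1$ is algebraic. (This is also the simplest case of \cite{BP}.)

That locus contains $\Sigma$, since $\ell(U_s)\leqslant N$ there. Hence $q_\gamma$ is constant, and $\int_\gamma\nabla_w[\omega]=0$. As this holds for every $\gamma$, the derivative lies in $W_{2n-3}$.
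\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition:rigidity}]
Suppose first that the models are Hodge--Tate. By Lemma~\ref{lemma:transfer}(3), the space $I_s\cap F^{n-1}\cap W_{2n-3}$ vanishes for $s\in\Sigma$. Its dimension is a sum of Hodge numbers of the variation $I$, so it vanishes for all $s$. By Lemma~\ref{lemma:derivative}, the class $[\omega]$ is flat. By Lemma~\ref{lemma:Torelli}, all pairs $(V_s,\Delta_s)$ are isomorphic.

Now suppose that the models are tempered. Put
$$
R=\big\{s\in S(\CC)\ \big|\ F^n_s=\overline{F^n_s}\big\}.
$$
Since $\int_\tau\omega=1$, this is the locus where $[\omega]$ is real. It contains $\Sigma$ by Lemma~\ref{lemma:transfer}(2).

We use the main theorem of \cite{BBKT}: the period map of an admissible graded-polarized integral variation is definable in the o-minimal structure $\mathbb{R}_{\mathrm{an},\exp}$. Here the arithmetic quotient of the mixed period space gets its definable structure from a semialgebraic fundamental set. The condition $F^n=\overline{F^n}$ is real algebraic and invariant under the arithmetic group. Hence $R$ is definable. By analytic cell decomposition \cite{DM}, it is a finite union of real-analytic cells.

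Let $w$ be tangent to one of these cells. Then $\nabla_w[\omega]$ is real. By Lemma~\ref{lemma:derivative},
$$
\nabla_w[\omega]\in F^{n-1}\cap\overline{F^{n-1}}\cap W_{2n-3}.
$$
This space is zero, because $F^{n-1}\cap\overline{F^{n-1}}$ vanishes in a pure Hodge structure of weight less than $2n-2$. So $[\omega]$ is flat along the cell.

Any two points of the cell are joined by a real-analytic arc in it. Locally the arc extends to a holomorphic disc in $S$. The periods of $\omega$ are holomorphic on this disc and constant on its real diameter, so they are constant. By Lemma~\ref{lemma:Torelli}, each cell gives one pair $(V,\Delta)$ up to isomorphism.
\end{proof}

\section{Roots of unity}
\label{section:roots}

To prove the second part of Theorem~\ref{theorem:main}, we bound $\ell(U)$ in terms of $n$ and $d$. We use Deligne's conjecture on $1$-motives, which is known up to isogeny.

\begin{theorem}[{\cite{BRS}, see also \cite{Ra}}]
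\label{theorem:motive}
Let $V$ be a projective variety over a number field $k\subset\CC$, and let $V'\subset V$ be closed. Let $M_\QQ$ be the largest mixed Hodge substructure of $H^j(V,V';\QQ(1))$ whose types $(p,q)$ satisfy $p,q\in\{0,-1\}$. Then there is a $1$-motive over $k$ and an isomorphism of its rational Hodge realization with $M_\QQ$ that is Galois equivariant after tensoring with $\QQ_l$, for every prime $l$.
\end{theorem}

\begin{lemma}
\label{lemma:roots}
Suppose that $V$ and $\Delta$ descend to a number field $k$, and that $\ell=\ell(U)$ is finite. Then the $\ell$-th roots of unity lie in an extension of $k$ whose degree is bounded in terms of $n$.
\end{lemma}

\begin{proof}
Poincar\'e duality identifies the lattice $W_{2-2n}H_n(U,\ZZ)$ with
$$
M=\big(W_2H^n_c(U,\ZZ)\big)(1).
$$
By Lemma~\ref{lemma:types}, this is an extension of a lattice of type $(0,0)$ by $\ZZ\tau\cong\ZZ(1)$. So $M_\QQ$ is the structure from Theorem~\ref{theorem:motive} for $V'=V\setminus U$ and $j=n$. The corresponding $1$-motive is $[L\to G]$. Here $G$ is a one-dimensional torus, and $L$ is a Galois lattice of rank less than $b_n(U)\leqslant c(n)$. By Minkowski's bound, over an extension $k'$ of bounded degree the lattice $L$ is constant and the torus $G$ is split.

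Thus $\mathrm{Gal}(\bar k/k')$ acts on $\tau$ by the cyclotomic character $\chi$. It fixes the Hodge classes in $M_\QQ$, since they form the realization of the submotive $\ker(L\to G)$. These classes are exactly the cycles on which $\Omega$ has period zero. Indeed, $F^0M_\CC$ is a hyperplane orthogonal to $F^nH^n(U)=\CC\Omega$.

Rescale $\Omega$ so that $\int_\tau\Omega=1$. Then $\Pi(U)=\frac1\ell\ZZ$. Choose $\gamma\in M$ with period $1/\ell$. Then $\ell\gamma-\tau$ is a Hodge class. For $\sigma\in\mathrm{Gal}(\bar k/k')$ we obtain
$$
\big(\chi(\sigma)-1\big)\tau=\ell(\sigma\gamma-\gamma)
$$
in the Galois module $M\otimes\widehat\ZZ$. The vector $\tau$ is primitive in $M$. Hence $\chi(\sigma)\equiv 1\pmod\ell$, so $k'$ contains the $\ell$-th roots of unity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main}(2)]
By Lemma~\ref{lemma:transfer}(1), the index $\ell(U)$ is finite. By Lemmas~\ref{lemma:descent} and~\ref{lemma:roots}, the roots of unity of order $\ell(U)$ lie in a number field whose degree is bounded in terms of $n$ and $d$. So $\ell(U)$ is bounded, and Proposition~\ref{proposition:rigidity} applies.
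\end{proof}

\section{Laurent polynomials}
\label{section:Laurent}

Let $\p$ be a nonconstant Laurent polynomial in $x_1,\ldots,x_n$, where $n\geqslant 2$. By a \emph{log Calabi--Yau compactification} of $\p$ we mean a proper terminal variety $Z\supset(\CC^*)^n$ with an extension $\f\colon Z\to\PP^1$ of $\p$, such that $D=\f^*(\infty)\sim -K_Z$ and $(Z,D)$ is log canonical. This includes the case considered in \cite{CP}, where $Z$ is smooth and $D$ is reduced with normal crossings.

\begin{lemma}
\label{lemma:Laurent}
Such a pair $(Z,\f)$ is a maximal Landau--Ginzburg model, with
$$
\Omega=\frac{1}{(2\pi i)^n}\frac{dx_1}{x_1}\wedge\ldots\wedge\frac{dx_n}{x_n}.
$$
It is defined over any field that contains the coefficients of $\p$.
\end{lemma}

\begin{proof}
A form with divisor $-D$ has no zeros or poles on the torus. So it is a monomial times the displayed form. By log canonicity, it has at most a simple pole along every toric divisor. This forces the monomial to be constant. The origin of $\A^n$ is then a point as in \eqref{equation:corner}.

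Every toric divisor is a pole of $\Omega$. Since $Z$ is terminal, it is also a pole of $\p$. Hence the origin is an interior point of the Newton polytope of $\p$.

The variety $Z$ is rational, so the Stein factorization of $\f$ has the form $Z\to\PP^1\to\PP^1$. Suppose the second map has degree at least two. Since $D$ is reduced, there are two points over $\infty$. A coordinate on $\PP^1$ with its zero and pole at these points is invertible on the torus, so it is a monomial. Then $\p$ is a function of this monomial, and its Newton polytope lies in a line. This is a contradiction, so the fibers of $\f$ are connected.

For the last claim, resolve the graph of $\p$ in $\PP^n\times\PP^1$ over the given field.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary:Laurent}]
By Theorem~\ref{theorem:main}(2), these polynomials fall into finitely many equivalence classes. Choose one $\p_i$ in each class. An equivalence $\varphi$ satisfies $\varphi^*\Omega=c\Omega$ for some $c\in\CC^*$, by Lemma~\ref{lemma:divisors}. On a dense open set the form $\varphi^*\Omega$ has integral periods. So $c\in\ZZ$ by Lemma~\ref{lemma:torus}. By symmetry, $c=\pm1$.

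Take a smooth model $Y$ that contains the torus. The constant term of $\p^j$ is $\int_\tau\p^j\Omega/\int_\tau\Omega$, where $\tau$ spans the line $W_{-2n}H_n(Y,\QQ)$. By \eqref{equation:correspondence}, this ratio is the same on every smooth model. The last claim follows.
\end{proof}

It remains to check our hypotheses on examples. We use the following criterion.

\begin{lemma}
\label{lemma:tame}
Let $Y$ be a smooth model of a log Calabi--Yau compactification of $\p$. Suppose that the tame symbols of $\{x_1,\ldots,x_n\}\in K^M_n(\CC(Y))$ along all prime divisors of $Y$ are torsion. Then the level is finite.
\end{lemma}

\begin{proof}
By the localization sequence for higher Chow groups \cite{Bl}, the symbol extends to a class in $\mathrm{CH}^n(Y\setminus C,n)\otimes\QQ$, for some closed $C$ of codimension at least two. Its cycle class lies in $H^n(Y\setminus C,\QQ)\cap F^n$ and is generically equal to $\pm[\Omega]$. By Lemma~\ref{lemma:types}, the class $[\Omega]$ is therefore rational on $Y\setminus C$. By Lemma~\ref{lemma:kernel}, it is rational on $Y$ modulo $W_{2n-4}$. Hence the finitely generated group $\Pi(Y)$ lies in $\QQ$.
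\end{proof}

\begin{proposition}
\label{proposition:Givental}
Let $\p$ be one of the following Laurent polynomials:
\begin{enumerate}
\item a linear combination, with nonzero coefficients, of the monomials given by the rays of the fan of a smooth toric Fano variety;
\item Givental's polynomial of a Fano complete intersection in $\PP^m$ of hypersurfaces of degrees $d_1,\ldots,d_k$, as in \cite[\S 3]{CP}.
\end{enumerate}
Then every log Calabi--Yau compactification of $\p$ is Hodge--Tate. Its level is finite in case (2), and also in case (1) if the coefficients are roots of unity.
\end{proposition}

\begin{proof}
In case (1), let $\mathbb{T}=(\CC^*)^n$, put $k=0$, and let $J_0$ be the set of terms of $\p$. In case (2), let $\mathbb{T}=\{u_0\cdots u_m=1\}$, and divide the functions $u_j$ into sets $J_0,\ldots,J_k$ with $|J_i|=d_i$ for $i\geqslant 1$. Define $Y^\circ\subset\mathbb{T}\times\A^1$ by
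$$
\sum_{u\in J_0}u=\lambda,\qquad \sum_{u\in J_i}u=1\quad(1\leqslant i\leqslant k).
$$
Then $Y^\circ$ is an open subset of $(\CC^*)^n$ on which $\lambda=\p$, and the variables of $\p$ are characters of $\mathbb{T}$. In case (2), these variables are the ratios of the elements of $J_i$ to a fixed one, for $i\geqslant 1$, together with all but one of the elements of $J_0$.

Compactify $\mathbb{T}$ using a smooth complete fan that refines the normal fans of the Newton polytopes of these equations. On the boundary orbit $O$ given by a weight $w\ne 0$, the equations become their $w$-initial forms. The functions $u$ that occur in these forms are, up to constants, part of a basis of characters of $\mathbb{T}$. In case (1), they come from a proper face of the fan polytope. In case (2), some $u_j$ has positive weight. It does not occur, because every equation has a term of weight zero.

So, unless it has no solutions, each initial equation can be written as
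$$
y_1+\ldots+y_j=1\qquad\text{or}\qquad y_1+\ldots+y_j=\lambda,
$$
where $j=0$ is allowed in the second form. The functions $y$ from all the equations are, up to constants, part of a basis of characters of $O$. Hence the closure $Y$ of $Y^\circ$ is smooth and transversal to the boundary orbits, and it is a smooth model.

Each stratum of $Y$ is a product of copies of $\A^1$, of $\CC^*$, and of the hyperplane arrangement complements
$$
P_j=\{y_1+\ldots+y_j=1\}\subset(\CC^*)^j.
$$
All of these have Hodge--Tate cohomology with compact supports. By excision and Poincar\'e duality, $H^n(Y)$ is of Hodge--Tate type.

Now assume that all the constants above are roots of unity. Let $G$ be a boundary stratum of codimension one, lying over an orbit $O$. Let $\mathcal{R}\subset K^M_*(\CC(G))\otimes\QQ$ be the subalgebra generated by the characters of $O$. It contains the tame symbol of $\{x_1,\ldots,x_n\}$ along $G$.

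On $P_j$ one has $\{y_1,\ldots,y_j\}=0$ by \cite[Lemma~1.3]{Mi}. The ring $H^*(P_j,\QQ)$ is the exterior algebra on the classes of $d\log y_i$ modulo the same single relation. So, by the K\"unneth formula, $d\log$ is injective on $\mathcal{R}$. It takes the tame symbol to a multiple of the residue of $\Omega$ along $G$. This residue is zero, because $\Omega$ is regular on $Y$. The tame symbols along divisors of $Y^\circ$ are trivial, so Lemma~\ref{lemma:tame} applies.
\end{proof}

\begin{example}
\label{example:sharp}
Let $\p=x+a/x+y+1/y$ with $a\ne 0,1$. It compactifies to a rational elliptic surface with a fiber of type $I_8$ over infinity. The other singular fibers lie over the four points $\pm2\pm2\sqrt a$. This set, taken up to affine transformations, determines $a$ up to inversion. So each equivalence class contains at most two of these polynomials.

All of them are Hodge--Tate by Proposition~\ref{proposition:Givental}. Taking $a\in\ZZ$, we see that Theorem~\ref{theorem:main}(2) fails without the finiteness of the level. If $a$ is a root of unity, then the level is finite. The model is then also tempered, since $W_{2-2n}H_n=H_n$ for $n=2$. Hence the bounds on $N$ and $d$ in Theorem~\ref{theorem:main} are necessary.
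\end{example}

\end{document}
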